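\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\dtwo}{\delta^{(2)}}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\FVol}{FVol}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\core}{core}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[2-dimensional Dehn functions above $x\log x$]{A characterization of 2-dimensional Dehn functions above $x\log x$}
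\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a function growing at least as fast as $x\log x$ is equivalent to the $2$-dimensional Dehn function of a group of type $\cF_3$ if and only if it is equivalent to a superadditive, upper semicomputable function. This determines the $2$-dimensional isoperimetric spectrum, and shows that no single recursive function bounds all $2$-dimensional Dehn functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Dehn function of a finitely presented group measures the area needed to fill a loop of given length in the universal cover of a presentation complex. Gromov~\cite{gromov} initiated the study of its analogues in higher dimensions. The first of these is the $2$-dimensional Dehn function $\dtwo_G(x)$, which measures the volume needed to fill a $2$-sphere of area at most $x$ by a ball. It is defined when $G$ is of type $\cF_3$, that is, when $G$ has a classifying space with finite $3$-skeleton. In each dimension, a basic problem is to decide which functions occur.

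In dimension one the answer is close to complete. Sapir, Birget and Rips~\cite{sbr} proved that every Dehn function is equivalent to the time function of a nondeterministic Turing machine, and they proved a near converse above $x^4$. Olshanskii~\cite{olshanskii} carried such realization results down to the quadratic range.

In dimension two our knowledge has come from particular families of groups. After the early computations in~\cite{abbpw,wp}, Brady, Bridson, Forester and Shankar~\cite{bbfs} realized $x^\alpha$ for a set of exponents containing every rational $\alpha\geq 3/2$. Brady and Forester~\cite{bf} showed that the exponents which occur are dense in $[1,\infty)$. Barnard, Brady and Dani~\cite{bbd} realized $\exp^n(\sqrt x)$ and $\exp^n(x)$ for every $n$, where $\exp^n$ is the $n$-fold iterate of the exponential. To our knowledge these are the fastest-growing $2$-dimensional Dehn functions that have been computed. Upper bounds for graphs of groups are given in~\cite{wp,bbd,lw}. There is also a general restriction: Papasoglu~\cite{papasoglu} proved that each $\dtwo_G$ is bounded above by a recursive function. The corresponding statement is false in dimension one and, by work of Young~\cite{young}, in every dimension greater than two.

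The purpose of this paper is to determine all $2$-dimensional Dehn functions that grow at least as fast as $x\log x$. A function $f\colon\N\to\N$ is \emph{superadditive} if $f(m)+f(n)\leq f(m+n)$ for all $m,n$. It is \emph{upper semicomputable} if the set $\{(n,m): f(n)\leq m\}$ is recursively enumerable, or equivalently if it is the pointwise limit of a computable non-increasing sequence of recursive functions. The relations $\preceq$ and $\simeq$ are recalled in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:main}
Let $f$ be a non-decreasing function with $f(x)\succeq x\log x$. The following are equivalent.
\begin{enumerate}
\item There is a group $G$ of type $\cF_3$ with $\dtwo_G\simeq f$.
\item $f$ is equivalent to a superadditive, upper semicomputable function $\N\to\N$.
\end{enumerate}
The implication $(1)\Rightarrow(2)$ holds without the growth hypothesis.
\end{theorem}

No bound on the time needed to compute $f$ is required. The theorem applies to the functions of~\cite{bbd}, to a tower of exponentials of height $x$, and to the Ackermann function. It also shows that Papasoglu's bound cannot be improved.

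\begin{cor}\label{cor:large}
For every recursive function $h$ there is a group $G$ of type $\cF_3$ with $\dtwo_G\succeq h$.
\end{cor}

For power functions nothing is lost to the growth hypothesis. Call a real number $\alpha$ \emph{upper semicomputable} if the set of rational numbers greater than $\alpha$ is recursively enumerable.

\begin{cor}\label{cor:spectrum}
Let $\alpha\geq1$. Then $x^\alpha$ is equivalent to the $2$-dimensional Dehn function of a group of type $\cF_3$ if and only if $\alpha$ is upper semicomputable. Moreover, some subquadratic $2$-dimensional Dehn functions are not equivalent to any recursive function.
\end{cor}

By contrast, every exponent that occurs in dimension one is a computable number~\cite{sbr}.

\begin{remark}\label{rem:limits}
We do not know whether the growth hypothesis can be removed from the implication $(2)\Rightarrow(1)$. Our construction always contributes a term $x\log x$, for a reason explained in Section~\ref{sec:overview}. Also, we prove only that our groups are of type $\cF_3$, whereas those of~\cite{bbd} have $3$-dimensional classifying spaces.
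\end{remark}

\begin{remark}
The construction draws on several earlier ideas. Scaled copies of a fixed complex appear in the level sets of Bestvina and Brady~\cite{bb}. Controlling these copies one height at a time, by branching a cube complex at its vertices, is due to Leary~\cite{leary}. Filling functions of related groups are studied in~\cite{abdy,bks}. Expanding maps of products of free groups are used in~\cite{bbd}, and an expanding direction is played against a contracting one in~\cite{bf}. Positive words without repeated two-letter subwords were used to obtain curvature bounds by Wise~\cite{wise}. Finite presentability comes from Sapir's aspherical Higman embedding~\cite{sapir}.

A different route to large lower bounds, through area distortion, was suggested by Pride; see~\cite[Remark 1.2]{bbd}. The difficulty noted there was to obtain an ambient group of type $\cF_3$, and embeddings into such groups are now available~\cite{bm}. We do not use them, since we need matching upper bounds.
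\end{remark}

Section~\ref{sec:prelim} contains definitions and the results we quote, and Section~\ref{sec:overview} describes the construction informally. The groups are defined in Section~\ref{sec:groups}. We prove the lower bound for their Dehn functions in Section~\ref{sec:lower} and the upper bound in Section~\ref{sec:upper}. Both bounds rest on an \emph{inversion lemma}, whose proof occupies Section~\ref{sec:inversion}. In Section~\ref{sec:necessity} we prove the implication $(1)\Rightarrow(2)$ and the corollaries.

\section{Preliminaries}\label{sec:prelim}

For non-negative functions $f,g$ we write $f\preceq g$ if there is $C\geq1$ with $f(x)\leq Cg(Cx)+Cx$ for all $x\geq1$. We write $f\simeq g$, and call the functions \emph{equivalent}, if $f\preceq g\preceq f$. Functions on $\N=\{0,1,\dots\}$ are extended to real arguments by rounding down. The letter $C$ denotes a constant which may change from one occurrence to the next.

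A group $G$ is of type $\cF_3$ exactly when $G=\pi_1W$ for a finite connected CW complex $W$ of dimension at most $3$ with $\pi_2W=0$. Following~\cite{bbfs}, a map from a compact $k$-manifold to the $k$-skeleton of $\wt W$ is \emph{admissible} if the preimage of the open $k$-cells is a disjoint union of open balls, each carried homeomorphically onto a cell. The number of these balls is the \emph{area} of the map when $k=2$, and its \emph{volume} when $k=3$. For an admissible $\psi\colon S^2\to\wt W$, let $\FVol(\psi)$ be the least volume of an admissible extension to the $3$-ball. Then
\[
\dtwo_G(x)=\sup\{\FVol(\psi): \psi \text{ is admissible of area at most } x\}.
\]
Up to equivalence, this does not depend on $W$~\cite{awp,bbfs}.

All chains are cellular, with integer coefficients, and $\|\cdot\|$ is the $\ell^1$-norm. For a $2$-cycle $z$, put $\Fill(z)=\min\{\|c\|:\partial c=z\}$. The following standard fact lets us work with chains.

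\begin{lemma}\label{lem:hurewicz}
If $\psi\colon S^2\to\wt W$ is admissible, then $\FVol(\psi)=\Fill(\psi_*[S^2])$.
\end{lemma}

\begin{proof}
An admissible extension of volume $V$ gives a filling chain of norm at most $V$. Conversely, suppose $\partial c=\psi_*[S^2]$. Join characteristic maps for the $\|c\|$ signed cells of $c$ by paths in the $2$-skeleton, to obtain a ball of volume $\|c\|$. Its boundary is homologous to $\psi$ in the simply connected complex $\wt W^{(2)}$, hence homotopic to $\psi$ there by the Hurewicz theorem. This homotopy adds no volume.
\end{proof}

A finite-dimensional cube complex is \emph{non-positively curved} if its vertex links are flag simplicial complexes. If it is also simply connected, then it is CAT(0) and so contractible; local finiteness is not needed. A subcomplex is \emph{locally convex} if its links are full subcomplexes of the ambient links. Each component of a locally convex subcomplex of a CAT(0) cube complex is convex, and so contractible. See~\cite[Chapters II.4 and II.5]{bh}.

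A presentation is \emph{aspherical} if its presentation $2$-complex is aspherical.

\begin{theorem}[Sapir {\cite[Theorem 1.1]{sapir}}]\label{thm:sapir}
A group given by an aspherical recursive presentation with finitely many generators embeds in a group with a finite aspherical presentation.
\end{theorem}

\begin{remark}\label{rem:re}
It makes no difference here whether the set of relators is recursive or only recursively enumerable. In the latter case, add a generator $g$ and the relator $g$, and multiply each old relator by $g^n$, where $n$ is the step at which it is enumerated. The set of relators becomes recursive, and the homotopy type of the presentation complex is unchanged.
\end{remark}

\section{Overview and geometric intuition}\label{sec:overview}

This section is informal, and the proofs do not depend on it.

\subsection{A sphere with an adjustable filling}
We begin with a finite $3$-complex $L$ that has free fundamental group and contains a sphere $\Sigma$. In the universal cover, $\Sigma$ does not bound. Imposing a suitable relation of length about $T$ produces a cover in which $\Sigma$ bounds a chain of norm about $T$. Imposing a shorter relation later makes the filling smaller. Thus the filling volume can be revised downwards as a computation proceeds, which is what an upper semicomputable function requires.

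\subsection{Blocks}
Next we build a finite $3$-complex $K$ which receives a map from $L$ at each scale $N\geq2$. The images of the simplices are called \emph{blocks}. For a fixed integer $\lambda$, a triangular block of size $N$ has area about $\lambda^N$. A tetrahedral block is a stack of rectangles of dimensions roughly
\[
\lambda^N\times1,\quad \lambda^{N-1}\times\lambda,\quad\dots,\quad 1\times\lambda^N,
\]
like a tetrahedron in the geometry Sol. Its volume is about $N\lambda^N$, and this is the source of the term $x\log x$.

Relations can be imposed on the different copies of $L$ independently. If we use the parameter $T(N)$ at scale $N$, we obtain a sphere of area about $\lambda^N$ with a filling of volume about $T(N)N\lambda^N$. We choose $T(N)$ to make this about $f(\lambda^N)$.

The main task is to show that nothing else happens. We prove that blocks cannot cancel much of one another, and that a $3$-chain whose boundary has norm $n$ differs from a sum of blocks by a chain of norm $O(n\log n)$. Every filling problem is thereby reduced to filling problems in the covers of $L$.

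\subsection{Finite presentability}
We have imposed infinitely many relations. They are all carried by a graph in $K$, and they form an aspherical presentation there. Sapir's theorem lets us derive them from a finite aspherical $2$-complex. Gluing this complex to $K$ adds no $3$-cells, and adds no $2$-cycles to the universal cover. The computation that enumerates the relations therefore has no effect on $\dtwo$, however long it takes.

\section{The groups}\label{sec:groups}

From here to the end of Section~\ref{sec:upper}, fix a superadditive, upper semicomputable function $f\colon\N\to\N$. Note that $f$ is non-decreasing.

\subsection{The complex $L$}
Let $F$ be free on $s_1,s_2,t$. For $k,T\geq1$ put
\[
\omega_k=\prod_{i=1}^{100}s_1s_2^{100k+i},\qquad r_k=t^{-1}\omega_k,\qquad Q_T=\langle s_1,s_2,t\mid r_k\ (k\geq T)\rangle .
\]
The word $\omega_k$ has length $10^4k+5150$. A subword of the cyclic word $r_k$ containing $s_1$ twice contains $s_1s_2^js_1$ or $s_1s_2^jt^{-1}$, and $j$ determines both $k$ and the position of the subword. So a piece of $r_k$ has length at most $200k+202$, and the presentation satisfies $C'(1/6)$. No relator is a proper power, so the presentation is aspherical~\cite{cch,ls}. By Greendlinger's lemma~\cite[Chapter V]{ls}, the Cayley graph of $Q_T$ has girth at least $T$.

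Take the wedge of a rose on $s_1,s_2,t$ with a $2$-sphere. Its second homotopy group is the free left $\Z F$-module generated by the sphere. Let $L^{\flat}$ be obtained by attaching three $3$-cells along the elements
\[
s_1-1,\qquad s_2-1,\qquad 2t-1 .
\]
Using simplicial mapping cones, we find a finite $3$-dimensional simplicial complex that contains the wedge as a subcomplex and is homotopy equivalent to $L^\flat$ relative to it. Let $L$ be its barycentric subdivision. Write $\Lambda\subset L$ for the rose and $\Sigma\subset L$ for the sphere. Both are full subcomplexes.

Let $\Gamma_1$ and $\Gamma_2$ be the subgraphs of $L$ spanned by the barycenters of the simplices of even and of odd dimension, respectively. Each simplex of $L$ is a join $\sigma=\sigma_1*\sigma_2$, where $\sigma_i$ is empty, a vertex of $\Gamma_i$, or an edge of $\Gamma_i$. Each edge of $\Lambda$ joins $\Gamma_1$ to $\Gamma_2$.

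Let $L_T\to L$ be the regular cover with group $Q_T$, and let $\Lambda_T\subset L_T$ be the preimage of $\Lambda$.

\begin{lemma}[Adjustable fillings]\label{lem:links}
The following hold, with $C$ independent of $T$.
\begin{enumerate}
\item $\Lambda_T$ is connected, and becomes contractible when disks are attached along all lifts of the loops $r_k$, $k\geq T$. The map $H_1(\Lambda_T)\to H_1(L_T)$ is an isomorphism.
\item Every $2$-cycle $\xi$ in $L_T$ bounds, and $\Fill(\xi)\leq CT\|\xi\|$.
\item The fundamental cycle of each lift of $\Sigma$ has $\Fill\geq T/C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from asphericity and the definition of $L^\flat$. A chain homotopy equivalence between the universal covers of $L$ and $L^\flat$ is given by finitely many finite matrices over $\Z F$. It descends to the $Q_T$-covers with norms bounded independently of $T$. So it is enough to prove (2) and (3) in the cover of $L^\flat$. There $C_2=\Z Q_T$, the element $1$ is a lift of $\Sigma$, and
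\[
\partial(c_1,c_2,c_3)=c_1(s_1-1)+c_2(s_2-1)+c_3(2t-1).
\]

By telescoping, $\omega_T-1$ bounds a chain of norm at most the length of $\omega_T$. Since $t=\omega_T$ in $Q_T$, we have $1=(2t-1)-2(\omega_T-1)$. Thus $\Fill(1)\leq CT$, which gives (2).

Suppose that $\partial(c_1,c_2,c_3)=1$ with $\sum\|c_i\|<T$. In the Cayley graph, take the edges $(g,gs_i)$ with $g$ in the support of $c_i$, for $i=1,2$, and the edges $(g,gt)$ with $g$ in the support of $c_3$. There are fewer than $T$ of them, so they form a forest. Hence there is a positive function $\theta$ on $Q_T$ with $\theta(gs_i)=\theta(g)$ and $\theta(gt)=\theta(g)/2$ along these edges. Its linear extension vanishes on $\partial(c_1,c_2,c_3)$ but not on $1$. This contradiction proves (3).
\end{proof}

\subsection{An expanding $2$-complex}
Put $\lambda=29$. Let $R$ be the graph with vertices $a,o,b$, an edge $p$ from $a$ to $o$, an edge $q$ from $o$ to $b$, and loops $x_i$ at $o$ for $i\in\Z/3\lambda\Z$. Let $w_i=x_ix_{i+1}x_{i+3}x_{i+6}\cdots$ be the word of length $\lambda$ whose successive indices differ by $1,2,\dots,\lambda-1$. Let $w,w',w''$ be disjoint subwords of $x_{3\lambda}x_{3\lambda-1}\cdots x_1$, each of length $\lambda-1$. Define $\varphi\colon R\to R$, fixing the vertices and linear on edges, by
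\[
\varphi(x_i)=w_i,\qquad \varphi(p)=pw',\qquad \varphi(q)=w''q .
\]
These positive words, together with $pwq$, are the \emph{bottom words}. By construction:
\begin{equation}\label{eq:words}
\text{no two-letter word occurs twice as a subword of the bottom words.}
\end{equation}
The $w_i$ have distinct first letters and distinct last letters. So $\varphi$ restricts to an immersion of the rose on the $x_i$, and is injective on $\pi_1R$.

\begin{definition}[The complex $M$]
Form the mapping torus of $\varphi$ by attaching $R\times[0,1]$ to $R$, with $(y,1)\sim y$ and $(y,0)\sim\varphi(y)$. Let $M$ be obtained from it by attaching a triangle along its base to the path $pwq$. The third vertex $*$ of the triangle is the \emph{apex}. The two new edges, from $*$ to $a$ and to $b$, are \emph{hairs}.
\end{definition}

The cells of $R\cup\{*\}$ are \emph{horizontal}, and the others are \emph{vertical}. There is a height function $M\to\R/\Z$ which vanishes on the horizontal cells and increases by one from the \emph{bottom} to the \emph{top} of each vertical cell. The top of the triangle and of each hair is $*$. Every other horizontal cell is the top of exactly one vertical cell.

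Let $M_a\subset M$ consist of the closed hair ending at $a$ and the vertical loop at $a$, and define $M_b$ likewise. Given a finite simplicial graph $\Gamma$ with oriented edges, take a copy $M_\varepsilon$ of $M$ for each edge $\varepsilon$, and a copy $M_v$ of $M_a$ for each vertex $v$. Identify all the apexes. Identify the subcomplexes $M_a,M_b$ of $M_\varepsilon$ with the complexes belonging to the initial and terminal vertices of $\varepsilon$. Call the result $M_\Gamma$, and put $M_\emptyset=\{*\}$. The \emph{type} of a cell of $M_\Gamma$ is the smallest simplex $\sigma$, possibly empty, for which the cell lies in $M_\sigma$.

Each $2$-cell of $M_\Gamma$ has perimeter $\lambda+3=32$. Subdivide it into a strip of $15$ squares, placed so that the two or three boundary edges not in its bottom lie, with their endpoints, in the interior of a long side of the strip. Call the new edges \emph{rungs}. This subdivision is used only to establish curvature conditions. The word \emph{cell} will always refer to the original structure.

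\begin{lemma}\label{lem:girth}
The vertex links of the square complex $M_\Gamma$ have girth at least $4$.
\end{lemma}

\begin{proof}
Each corner of a $2$-cell contributes a path with distinct endpoints to a link. If one side of the corner is vertical, then a rung ends there and the path has length two. So an embedded cycle through the end of a vertical edge has length at least $4$. Any other embedded cycle is made of corners between consecutive letters of bottom words. Each of these joins the terminal end of an edge to the initial end of an edge, and by~\eqref{eq:words} no two join the same pair. Such a cycle therefore uses at least four corners.
\end{proof}

\subsection{The complexes $Y$ and $K$}
Give the complex
\[
\bigcup_{\sigma_1*\sigma_2\subset L}M_{\sigma_1}\times M_{\sigma_2}\ \subset\ M_{\Gamma_1}\times M_{\Gamma_2}
\]
its product cell structure. The type of a product cell is the join of the types of its factors. The sum of the two heights defines an infinite cyclic cover with a real-valued height function. Let $*_N$ be the vertex of this cover that lies over $(*,*)$ and has height $N$.

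\begin{definition}
Let $Y$ be the union of the closed cells of the cover on which the height is non-negative, with the isolated vertex $*_0$ discarded. Let $K\subset Y$ be the union of the closed cells on which the height lies in $[0,1]$. Put $Y^\circ=Y\setminus\{*_N:N\geq2\}$. For a subcomplex $L'\subset L$, let $Y_{L'}$, $K_{L'}$ and $Y^\circ_{L'}$ be the parts formed by the cells whose type lies in $L'$.
\end{definition}

A cell of $K$ has at most one vertical factor. Hence $K$ is a finite $3$-complex and $K_\Lambda$ is a graph. For $N\geq2$ the link of $*_N$ in $Y_{L'}$ is a subdivision of $L'$, and we identify it with $L'$.

\begin{lemma}\label{lem:npc}
The product subdivision makes $Y$ a non-positively curved cube complex. If $L'\subset L$ is full, then $Y_{L'}$ is locally convex.
\end{lemma}

\begin{proof}
A simplex $\rho$, possibly empty, in the link of a vertex of $M_{\Gamma_i}$ is a corner of a cube. This cube lies in a unique smallest cell. Let $\type(\rho)$ be the type of that cell. Put $d(\rho)=1$ if the cell is vertical and the corner is at its top, and $d(\rho)=0$ otherwise. Every corner of a square either has a rung as one side or lies between consecutive letters of a bottom word. Hence every non-empty $\rho$ has a vertex $\hat\rho$ with the same type and the same value of $d$. Put $\hat\rho=\emptyset$ if $\rho=\emptyset$.

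The link of a vertex of $Y$ at height $j$ consists of the joins $\rho_1*\rho_2$, taken from the links in the two factors, such that
\[
\type(\rho_1)*\type(\rho_2)\subset L\qquad\text{and}\qquad d(\rho_1)+d(\rho_2)\leq j .
\]
By Lemma~\ref{lem:girth}, a set of pairwise adjacent vertices in this link is the vertex set of some join $\rho_1*\rho_2$ of simplices from the factors. The two conditions hold for $\hat\rho_1*\hat\rho_2$, so they hold for $\rho_1*\rho_2$. Thus the link is flag. If these vertices all lie in the link in $Y_{L'}$, then $\type(\rho_1)$ and $\type(\rho_2)$ lie in $L'$. When $L'$ is full, so does their join.
\end{proof}

\begin{lemma}\label{lem:retract}
If $L'\subset L$ is a non-empty connected subcomplex, then $K_{L'}$ is connected and is a deformation retract of $Y^\circ_{L'}$.
\end{lemma}

\begin{proof}
Call the apex, the hairs and the triangles of $M_{\Gamma_i}$ \emph{cone cells}. The other cells come in pairs, each consisting of a vertical cell and its top. Build $Y_{L'}$ from $K_{L'}$ by adding the cells of maximal height $N$, for $N=2,3,\dots$ in turn.

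First add the products of two cone cells. They form a cone on $L'$ with vertex $*_N$, attached along its base. Once $*_N$ is deleted, this deformation retracts to the part already built. Pair the remaining cells using the first factor if it is not a cone cell, and using the second factor otherwise. Add the pairs of the latter kind first, and within each kind proceed by increasing dimension. Each step is an elementary expansion. This gives the deformation retraction.

For $N\geq1$, we can pass from $*_N$ to $*_{N+1}$ by going down a hair, up a vertical loop and up a hair. From any other vertex we can climb a vertical loop to a great height, and then follow a path of bounded length to some $*_N$. So $Y_{L'}$ is connected. Since $L'$ is connected, so is $Y^\circ_{L'}$.
\end{proof}

\subsection{Scaled copies of $L$}\label{sec:scaled}
The cone cells of $M_{\Gamma_i}$ form a cone on $\Gamma_i$. For $y\in\Gamma_i$, let $S(y,h)$, $h\geq0$, be the path that starts at $*$, runs down the cone line through $y$, and then continues down the vertical segments of the mapping torus, losing height at unit speed. This defines a continuous map $S\colon\Gamma_i\times[0,\infty)\to M_{\Gamma_i}$, with $S(y,h)=*$ only when $h=0$.

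For $N\geq2$, consider the staircase path in the plane with successive vertices
\[
(N,0),\ (N-1,0),\ (N-1,1),\ (N-2,1),\ \dots,\ (0,N-1),\ (0,N).
\]
Use it as the interval coordinate of the join $\Gamma_1*\Gamma_2\supset L$, with $(N,0)$ at the end belonging to $\Gamma_1$. A point of $L$ is then described by $y_1\in\Gamma_1$, $y_2\in\Gamma_2$ and a point $(h_1,h_2)$ of the staircase. Define $m_N\colon L\to K$ by sending this point to the lift of
\[
\bigl(S(y_1,h_1),S(y_2,h_2)\bigr)\quad\text{at height }N-h_1-h_2 .
\]
The map $m_N$ is well defined and cellular, and it takes each simplex $\sigma$ into $K_\sigma$.

Scaling $(h_1,h_2)$ towards $(0,0)$ extends $m_N$ to a map from the cone on $L$ to $Y$. The cone on $\sigma$ goes into $Y_\sigma$, the cone point goes to $*_N$, and every other point goes into $Y^\circ$. Consequently, for every subcomplex $L'$, \emph{the map $m_N|_{L'}$ is homotopic in $Y^\circ_{L'}$ to the inclusion of the link of $*_N$.}

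\subsection{A branched cover}
For $N\geq2$, let $T(N)$ be the least integer $T\geq1$ with $f(\lambda^N)\leq TN\lambda^N$. Thus
\begin{equation}\label{eq:T}
f(\lambda^N)\ \leq\ T(N)N\lambda^N\ \leq\ f(\lambda^N)+N\lambda^N .
\end{equation}
Regard the $r_k$ as loops in $\Lambda$, and let $\cR$ be the family of loops $m_N(r_k)$ in $K_\Lambda$ with $N\geq2$ and $k\geq T(N)$. Since $f$ is upper semicomputable, $\cR$ is recursively enumerable. Define
\[
G_0=\pi_1K/\langle\!\langle\cR\rangle\!\rangle=\pi_1Y^\circ/\langle\!\langle\cR\rangle\!\rangle ,
\]
and let $Z\to K$ and $X^\circ\to Y^\circ$ be the regular covers with group $G_0$. The next two proofs adapt the method of~\cite{leary}.

\begin{lemma}\label{lem:kernel}
The homomorphism $F=\pi_1L\to G_0$ induced by $m_N$ has the same kernel as $F\to Q_{T(N)}$.
\end{lemma}

\begin{proof}
We may replace each $m_{N'}$ by the inclusion of the link of $*_{N'}$. The loops $r_k$ with $k\geq T(N)$ in the link of $*_N$ die in $G_0$ by definition. For the converse, let $v$ be a lift of $*_N$ to the CAT(0) complex $\wt Y$, and let $\wt Y^\circ\subset\wt Y$ be the preimage of $Y^\circ$. Suppose that a loop in the link of $*_N$ dies in $G_0$. In $\pi_1\wt Y^\circ$, its lift to the link of $v$ is a product of conjugates of loops $r_k^{\pm1}$, each lying in the link of a lift $v'$ of some $*_{N'}$, with $k\geq T(N')$.

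Geodesics to $v$ retract $\wt Y\setminus\{v\}$ onto a small sphere about $v$, which is a copy of $L$. This retraction kills the factors with $v'\neq v$, since they contract near $v'$. So the given loop lies in the normal closure in $F$ of the $r_k$ with $k\geq T(N)$.
\end{proof}

Complete $X^\circ$ to a cube complex $X$ by adding one vertex for each component of the preimage of each punctured neighborhood of $*_N$, $N\geq2$. By Lemma~\ref{lem:kernel}, a new vertex over $*_N$ has link $L_{T(N)}$, suitably subdivided. Covers of flag complexes are flag, so $X$ is non-positively curved. The group $\pi_1X^\circ$ is normally generated by loops in these links, so $X$ is simply connected. Hence $X$ is CAT(0). Write $X_{L'}$, $X^\circ_{L'}$ and $Z_{L'}$ for the preimages of $Y_{L'}$, $Y^\circ_{L'}$ and $K_{L'}$. By Lemma~\ref{lem:npc}, the components of $X_{L'}$ are contractible whenever $L'$ is full.

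\begin{prop}\label{prop:Z}
The cover $Z$ has the following properties.
\begin{enumerate}
\item $H_2(Z)=0$, and $H_1(Z_\Lambda)\to H_1(Z)$ is an isomorphism.
\item For each simplex $\sigma$ of $L$, the components of $Z_\sigma$ are simply connected.
\item Attaching disks to $K_\Lambda$ along $\cR$ gives an aspherical $2$-complex, whose fundamental group $H$ maps injectively to $G_0$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:retract}, $X^\circ_{L'}$ deformation retracts to $Z_{L'}$ when $L'$ is $L$, $\Lambda$ or a simplex. The complex $X_{L'}$ is obtained from $X^\circ_{L'}$ by coning off the links of the new vertices.

(1) The Mayer--Vietoris sequence gives compatible isomorphisms
\[
H_k(Z)\cong\bigoplus H_k(L_{T(N)}),\qquad H_k(Z_\Lambda)\cong\bigoplus H_k(\Lambda_{T(N)})\qquad(k\geq1),
\]
with one summand for each new vertex. Apply Lemma~\ref{lem:links}.

(2) The links of the new vertices in $X_\sigma$ are disjoint unions of simplices. Up to homotopy, coning them off adds only vertices and edges. So the fundamental group of a component of $X^\circ_\sigma$ injects into that of a component of $X_\sigma$, which is trivial.

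(3) Take a component of $Z_\Lambda$, and attach disks along all lifts of the loops in $\cR$. The result is a regular cover of the $2$-complex in the statement, and its deck group is the image of $\pi_1K_\Lambda$ in $G_0$. Up to homotopy, we have attached to a component of $X^\circ_\Lambda$ disks that make each of the connected links $\Lambda_{T(N)}$ contractible, by Lemma~\ref{lem:links}(1). The result is therefore homotopy equivalent to a component of $X_\Lambda$, and is contractible. Both assertions follow.
\end{proof}

\subsection{The group $G$}
Collapsing a maximal tree in the finite graph $K_\Lambda$ gives an aspherical presentation of $H$ with a recursively enumerable set of relators. By Theorem~\ref{thm:sapir} and Remark~\ref{rem:re}, $H$ embeds in the fundamental group $H'$ of a finite aspherical $2$-complex $K'$. Choose a cellular map $K_\Lambda\to K'$ inducing $\pi_1K_\Lambda\to H\to H'$. Let $W$ be the union of its mapping cylinder with $K$, glued along $K_\Lambda$, and put $G=\pi_1W$.

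\begin{prop}\label{prop:G}
We have $\pi_2W=0$, so $G$ is of type $\cF_3$. The preimage of $K$ in $\wt W$ is a disjoint union of copies of $Z$. It contains every $3$-cell, and supports every $2$-cycle, of $\wt W$.
\end{prop}

\begin{proof}
By van Kampen's theorem and Proposition~\ref{prop:Z}(3), $G$ is the amalgam $G_0*_HH'$. So $G_0$ and $H'$ embed in $G$. Hence the preimage of $K$ is a disjoint union of copies of $Z$, and the preimage of the mapping cylinder has contractible components. These two preimages meet in the copies of $Z_\Lambda$. The Mayer--Vietoris sequence reads
\[
\bigoplus H_2(Z)\to H_2(\wt W)\to\bigoplus H_1(Z_\Lambda)\to\bigoplus H_1(Z),
\]
so $\pi_2W=H_2(\wt W)=0$ by Proposition~\ref{prop:Z}(1). Since $K_\Lambda$ is a graph, the mapping cylinder is $2$-dimensional. Thus all $3$-cells lie over $K$, and so do all $2$-cycles, because they are boundaries.
\end{proof}

\section{Lower bounds}\label{sec:lower}

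Let $\cL_N\to L$ be the pullback of the cover $Z\to K$ by $m_N$. By Lemma~\ref{lem:kernel}, $\cL_N$ is a disjoint union of copies of $L_{T(N)}$. Put $\cL=\bigsqcup_{N\geq2}\cL_N$. Write $m$ both for the natural map $\cL\to Z$ and for the induced chain map. For a chain $\xi$ in $\cL$, let $\xi_N$ be its part in $\cL_N$.

\begin{definition}[Blocks and pieces]
A \emph{block} of size $N$ and type $\sigma$ is the image under $m$ of a simplex of $\cL_N$ lying over $\sigma$. A \emph{piece} of type $\sigma$ is a component of $Z_\sigma$.
\end{definition}

The links of the vertices $*_N$, $N\geq2$, in $Y_\sigma$ are contractible, so $K_\sigma\subset Y_\sigma$ is a homotopy equivalence. By Proposition~\ref{prop:Z}(2), we may identify a piece with the preimage of $K_\sigma$ in the universal cover $U$ of $Y_\sigma$. Call the lifts of the $*_N$ to $U$ \emph{peaks}. The cone extension in Section~\ref{sec:scaled} shows that the blocks of size $N$ and type $\sigma$ in this piece are indexed by the peaks of height $N$.

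\subsection{Moving down and up}
The universal cover $\wt M$ has a real-valued height function. A \emph{level} is a component of the union of its horizontal cells. Since $\varphi$ is injective on $\pi_1R$, a level is either a single apex or a tree that covers $R$. A $2$-cell \emph{stands on} the level containing its bottom.

Let $\cE$ be the set of horizontal edges and apexes of $\wt M$. Each $u\in\cE$ is the top of exactly one $2$-cell. Let $Ju$ be the sum of the edges in the bottom of that cell. This defines a homomorphism $J\colon\Z\cE\to\Z\cE$, which lowers height by one. For $k\geq1$, the chain $J^ku$ is a positively oriented path of length at most $2\lambda^k$. Let $\Pi\colon\Z\cE\to\Z\cE$ be the projection that fixes apexes and kills edges.

We need a left inverse of $J$ whose $k$th power has norm about $\lambda^{-k}$. No such inverse exists over the integers, but one exists on average. Below, $\E$ denotes expectation.

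\begin{lemma}[Inversion lemma]\label{lem:inversion}
For every integer $j_0$ there is a random homomorphism $P\colon\Z\cE\to\Z\cE$ with the following properties.
\begin{enumerate}
\item $P$ kills apexes, and takes each edge to a combination of the tops of $2$-cells standing on its level.
\item $PJu=u$ for every $u\in\cE$ of height greater than $j_0$.
\item $\E\|P^ku\|\leq2\lambda^{-k}$ for all $u\in\cE$ and $k\geq0$.
\item $\sum_{k\geq0}\lambda^k\,\E\|\Pi P^ku\|\leq2$ for all $u\in\cE$.
\end{enumerate}
\end{lemma}

This is proved in Section~\ref{sec:inversion}. In each application, (2) is needed for only finitely many $u$, and we take $j_0$ below all their heights. By (3), any given integer chain is almost surely killed by some power of $P$. By (1) and (2), for an apex $v$ we have
\begin{equation}\label{eq:dual}
\Pi P^iJ^kv=\begin{cases}v&\text{if } i=k,\\0&\text{otherwise.}\end{cases}
\end{equation}

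Now let $\sigma$ be a tetrahedron. Then $U$ covers a component of the subcomplex of $\wt M\times\wt M$ formed by the cells of non-negative height. Let $\Omega_k$ be the free abelian group on the cells of $U$ at height $k$ that project to products $u\times u'$ with $u,u'\in\cE$. Applying $J$, $P$ or $\Pi$ in the $i$th factor gives homomorphisms
\[
J_i\colon\Omega_{k+1}\to\Omega_k,\qquad P_i\colon\Omega_k\to\Omega_{k+1},\qquad \Pi_i\colon\Omega_k\to\Omega_k\qquad(i=1,2,\ k\geq0).
\]
We use independent copies of $P$ in the two factors.

To see that these maps make sense in $U$, let $\wt M(A)$ be the component containing a level $A$ of the part of $\wt M$ at or above the height of $A$. It deformation retracts to $A$, so it is contractible. If the heights of $A$ and $A'$ have non-negative sum, then every component of the preimage of $\wt M(A)\times\wt M(A')$ in $U$ is a homeomorphic copy of it. We compute in these copies. It follows that operators with different subscripts commute, and that~\eqref{eq:dual} and parts (2)--(4) of Lemma~\ref{lem:inversion} hold in each factor.

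If $\sigma=\sigma_1*\sigma_2$ is a triangle with $\sigma_1$ an edge, then $J_1$, $P_1$ and $\Pi_1$ are defined in the same way on the cells of $U$ of the form $u\times(\text{apex})$. The case in which $\sigma_2$ is an edge is symmetric.

\subsection{The shape of a block}
Every $3$-cell of $Z$ lies in a unique tetrahedral piece. It has the form $(2\text{-cell})\times(\text{horizontal edge})$ or $(\text{horizontal edge})\times(2\text{-cell})$. Recording the cells of each kind by their tops, we write a $3$-chain in the piece as
\[
c=(\alpha,\beta),\qquad\alpha,\beta\in\Omega_1,\qquad\Pi_2\alpha=\Pi_1\beta=0 ,
\]
with $\|c\|=\|\alpha\|+\|\beta\|$.

Call a product of two horizontal edges a \emph{plate}. A plate lies in a unique tetrahedral piece, and only $3$-cells of that piece have it in their boundary. Orient each $2$-cell of $M$ so that its bottom appears in its boundary with a minus sign, and use product orientations. Then the part of $\partial c$ consisting of plates is $z_1-z_0$, where
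\begin{equation}\label{eq:z}
z_0=J_1\alpha-J_2\beta\in\Omega_0,\qquad z_1=(1-\Pi_1)\alpha-(1-\Pi_2)\beta\in\Omega_1 .
\end{equation}
Define the \emph{defect} of $c$ to be $D(c)=\|z_0\|+\|z_1\|$.

Reading off the steps of the staircase, we see that the tetrahedral block with peak $v$ of height $N$ is, up to orientation, the chain $(\alpha_v,\beta_v)$ with
\begin{equation}\label{eq:block}
\alpha_v=\sum_{\substack{i+j=N-1\\ i\geq0,\ j\geq1}}J_1^iJ_2^jv,\qquad
\beta_v=\sum_{\substack{i+j=N-1\\ i\geq1,\ j\geq0}}J_1^iJ_2^jv .
\end{equation}
It has defect zero, and its norm is at most $8(N-1)\lambda^{N-1}\leq N\lambda^N$.

Similarly, $m_N$ is admissible on each triangle $\sigma$, with area at most $4\sum_{i<N}\lambda^i\leq\lambda^N$. Suppose that $\sigma_1$ is an edge. In the block of type $\sigma$ with peak $v$, cells of the form $(\text{horizontal edge})\times(\text{hair})$ arise only from the step between $(N-1,0)$ and $(N-1,1)$. Their tops form the chain $J_1^{N-1}v$.

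\begin{lemma}[Independence of blocks]\label{lem:indep}
For every $2$-chain $\xi$ and every $3$-chain $\gamma$ in $\cL$,
\[
\sum_N\lambda^N\|\xi_N\|\leq2\lambda\|m\xi\|\qquad\text{and}\qquad\sum_N(N-2)\lambda^N\|\gamma_N\|\leq4\lambda\|m\gamma\| .
\]
\end{lemma}

\begin{proof}
Consider a piece of triangular type $\sigma$, say with $\sigma_1$ an edge. Let $\mu_N$ be the combination of peaks that records the blocks of $\xi_N$ of type $\sigma$ in this piece. The cells $(\text{horizontal edge})\times(\text{hair})$ of the piece have type $\sigma$, so they occur in no triangular block of another type or another piece. Hence the part of $m\xi$ on these cells has the same norm as $\eta=\sum_NJ_1^{N-1}\mu_N$. By~\eqref{eq:dual}, $\mu_N=\Pi_1P_1^{N-1}\eta$. Lemma~\ref{lem:inversion}(4) gives $\sum_N\lambda^{N-1}\|\mu_N\|\leq2\|\eta\|$. Summing over all triangular pieces proves the first inequality.

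Next consider a tetrahedral piece. Let $\mu_N$ record the blocks of $\gamma_N$ in it, and let $(\alpha,\beta)$ be the part of $m\gamma$ in it. By~\eqref{eq:dual} and~\eqref{eq:block},
\[
\mu_{i+j+1}=\Pi_1P_1^i\,\Pi_2P_2^j\,\alpha\qquad(i,j\geq1).
\]
On a single cell $u\times u'$, the norm of the image under this operator is the product of the norms in the two factors. These are independent, so Lemma~\ref{lem:inversion}(4) gives
\[
\sum_N(N-2)\lambda^{N-1}\|\mu_N\|=\sum_{i,j\geq1}\lambda^{i+j}\|\mu_{i+j+1}\|\leq4\|\alpha\| .
\]
Now sum over the tetrahedral pieces.
\end{proof}

\subsection{Recognizing blocks}
Let $c=(\alpha,\beta)$ be a $3$-chain in a tetrahedral piece. Put $\eta_1=z_0-J_2z_1$ and $\eta_2=J_1z_1-z_0$. Both have norm at most $CD(c)$.

\begin{lemma}\label{lem:expand}
Almost surely, the following sums are finite and
\begin{align}
\alpha&=\sum_{k\geq1}J_2^{k-1}P_1^k\,(\eta_1+J_2\Pi_2\beta),\label{eq:alpha}\\
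\beta&=\sum_{k\geq1}J_1^{k-1}P_2^k\,(\eta_2+J_1\Pi_1\alpha).\label{eq:beta}
\end{align}
\end{lemma}

\begin{proof}
By~\eqref{eq:z} we have $J_1\alpha=J_2(1-\Pi_1)\alpha+\eta_1+J_2\Pi_2\beta$. Apply $P_1$. Since $P_1\Pi_1=0$, we obtain
\[
\alpha=J_2P_1\alpha+P_1(\eta_1+J_2\Pi_2\beta).
\]
Substitute this equation into itself repeatedly. The remainder after $\ell$ steps is $J_2^\ell P_1^\ell\alpha$, which almost surely vanishes for large $\ell$. This proves~\eqref{eq:alpha}, and~\eqref{eq:beta} is symmetric.
\end{proof}

\begin{lemma}[Subtracting blocks]\label{lem:subtract}
By subtracting from $c$ an integer combination of blocks in its piece, we can arrange that $\|\Pi_2\beta\|\leq CD(c)$. If $D(c)=0$, then $c$ is an integer combination of blocks.
\end{lemma}

\begin{proof}
Put $\mu_{k+1}=\Pi_2P_2^k\Pi_1\alpha$. This is an integer combination of peaks of height $k+1$, and almost surely it vanishes for large $k$. Applying $\Pi_2$ to~\eqref{eq:beta} gives
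\[
\Pi_2\beta=\sum_{k\geq1}J_1^{k-1}\Pi_2P_2^k\eta_2+\sum_{N\geq2}J_1^{N-1}\mu_N .
\]
By Lemma~\ref{lem:inversion}(4), the first sum has expected norm at most $CD(c)$. Fix an outcome for which it has at most this norm and the almost sure statements hold. Subtract from $c$ the blocks recorded by the $\mu_N$. This does not change $z_0$ or $z_1$. It removes the second sum, because $\Pi_2\beta_v=J_1^{N-1}v$ by~\eqref{eq:block}. This proves the first assertion.

If $D(c)=0$, then the new chain has $\Pi_2\beta=0$ and $\eta_1=0$. Equation~\eqref{eq:alpha}, applied to the new chain, gives $\alpha=0$. Then $z_1=0$ gives $\beta=0$.
\end{proof}

\subsection{The lower bound}

\begin{prop}[Lower bound]\label{prop:lower}
$\dtwo_G\succeq f$.
\end{prop}

\begin{proof}
Let $N\geq3$, and let $\Sigma_N$ be a lift of $\Sigma$ to $\cL_N$, regarded also as a cycle. The restriction of $m$ to $\Sigma_N$ is an admissible sphere of area at most $C\lambda^N$ in a copy of $Z$ in $\wt W$. Let $c$ be a $3$-chain of least norm with $\partial c=m\Sigma_N$. By Proposition~\ref{prop:G}, it lies in that copy of $Z$.

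Triangular blocks contain no plates, so the part of $c$ in each piece has defect zero. By Lemma~\ref{lem:subtract}, $c=m\gamma$ for some $3$-chain $\gamma$ in $\cL$. By Lemma~\ref{lem:indep}, $m$ is injective on $2$-chains, so $\partial\gamma=\Sigma_N$. Lemma~\ref{lem:links}(3) gives $\|\gamma_N\|\geq T(N)/C$. Using Lemma~\ref{lem:indep} again, and then~\eqref{eq:T}, we get
\[
\|c\|\ \geq\ (N-2)\lambda^NT(N)/C\ \geq\ f(\lambda^N)/(3C).
\]
By Lemma~\ref{lem:hurewicz}, $f(\lambda^N)\leq C\dtwo_G(C\lambda^N)$ for all $N\geq3$. Every $x\geq1$ satisfies $x\leq\lambda^N\leq\lambda^3x$ for some $N\geq3$, and both functions are non-decreasing.
\end{proof}

\section{Upper bounds}\label{sec:upper}

We first show that a chain of small defect is close to a combination of blocks. It is important that the boundary of the error satisfies a linear bound, since this quantity will become the argument of $f$.

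\begin{lemma}[Approximation by blocks]\label{lem:approx}
A $3$-chain of defect $D$ in a tetrahedral piece is the sum of an integer combination of blocks and a chain $c$ with
\[
\|c\|\leq CD\log(D+2)\qquad\text{and}\qquad\|\partial c\|\leq CD .
\]
\end{lemma}

\begin{proof}
Let $c=(\alpha,\beta)$ be the chain left after the subtraction in Lemma~\ref{lem:subtract}. It has defect $D$, and $\|\Pi_2\beta\|\leq CD$. Apply Lemma~\ref{lem:expand} to this fixed chain, with new random maps $P_1,P_2$. Then
\begin{equation}\label{eq:alpha2}
\alpha=\sum_{k\geq1}J_2^{k-1}P_1^k\eta,\qquad\text{where }\eta=\eta_1+J_2\Pi_2\beta\text{ has norm at most }CD.
\end{equation}
Applying $\Pi_1$ and using Lemma~\ref{lem:inversion}(4), we find that $\|\Pi_1\alpha\|\leq CD$. Let $\theta=(1-\Pi_1)\alpha$, which is a chain of plates. By~\eqref{eq:z},
\begin{equation}\label{eq:theta}
\|\alpha-\theta\|+\|\beta-\theta\|\leq CD .
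\end{equation}

\smallskip\noindent\textbf{Volume.}
Let $\ell\geq1$ be least with $\lambda^\ell\geq8\|\eta\|$, so that $\ell\leq C\log(D+2)$. By Lemma~\ref{lem:inversion}(3), $\E\|P_1^\ell\eta\|\leq1/4$. Since $P_1^\ell\eta$ is an integer chain, it vanishes with probability at least $3/4$. By Markov's inequality,
\[
\sum_{k=1}^{\ell}\lambda^k\|P_1^k\eta\|\leq4\ell\|\eta\|
\]
with probability at least $1/2$. With positive probability both events occur, and then~\eqref{eq:alpha2} gives $\|\alpha\|\leq C\ell D$. The bound on $\|c\|$ follows from~\eqref{eq:theta}.

\smallskip\noindent\textbf{Boundary.}
For a product of horizontal cells, let $\partial_i$ denote the boundary taken in the $i$th factor. The image of an edge under $J^{k-1}$ is a path, so its boundary has norm at most $2$. Hence~\eqref{eq:alpha2} gives
\[
\|\partial_2\alpha\|\leq2\sum_{k\geq1}\E\|P_1^k\eta\|\leq CD .
\]
Since $\|\Pi_1\alpha\|\leq CD$, equation~\eqref{eq:beta} gives $\|\partial_1\beta\|\leq CD$ in the same way. By~\eqref{eq:theta}, it follows that $\|\partial\theta\|\leq\|\partial_1\theta\|+\|\partial_2\theta\|\leq CD$.

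Consider the $3$-chain $(\theta,\theta)$. Apart from plates, its boundary has two cells for each edge of $\partial\theta$. They are obtained by replacing one or the other factor of the edge with the vertical cell below it. So this part of the boundary has norm at most $CD$. By~\eqref{eq:theta}, $c$ differs from $(\theta,\theta)$ by at most $CD$ cells, so the part of $\partial c$ not consisting of plates also has norm at most $CD$. The part consisting of plates has norm $D$.
\end{proof}

\begin{prop}[Upper bound]\label{prop:upper}
Every $2$-cycle $z$ in $\wt W$ with $\|z\|=n$ satisfies
\[
\Fill(z)\leq Cf(Cn)+Cn\log(n+2).
\]
\end{prop}

\begin{proof}
Taking $C$ to be an integer, the right side is superadditive in $n$. So by Proposition~\ref{prop:G} we may assume that $z$ lies in one copy of $Z$. Choose any $3$-chain in $Z$ with boundary $z$, and split it among the tetrahedral pieces. The defects of the parts add up to the norm of the part of $z$ consisting of plates, which is at most $n$. Lemma~\ref{lem:approx} therefore gives $3$-chains $\gamma$ in $\cL$ and $c$ in $Z$ with
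\[
z=\partial(m\gamma+c),\qquad\|c\|\leq Cn\log(n+2),\qquad\|\partial c\|\leq Cn .
\]
Put $\xi=\partial\gamma$. Then $m\xi=z-\partial c$ has norm at most $Cn$, and Lemma~\ref{lem:indep} gives
\begin{equation}\label{eq:weights}
\sum_N\lambda^N\|\xi_N\|\leq Cn .
\end{equation}
In particular, $N\leq C\log(n+2)$ whenever $\xi_N\neq0$.

By Lemma~\ref{lem:links}(2), $\xi=\partial\gamma'$ for a chain $\gamma'$ with $\|\gamma'_N\|\leq CT(N)\|\xi_N\|$. Then $z=\partial(m\gamma'+c)$. A tetrahedral block of size $N$ has norm at most $N\lambda^N$, so~\eqref{eq:T} gives
\[
\|m\gamma'\|\ \leq\ C\sum_NT(N)N\lambda^N\|\xi_N\|\ \leq\ C\sum_Nf(\lambda^N)\|\xi_N\|+C\sum_NN\lambda^N\|\xi_N\| .
\]
By~\eqref{eq:weights} and the superadditivity of $f$, the first sum on the right is at most $f(Cn)$. The second is at most $Cn\log(n+2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, $(2)\Rightarrow(1)$]
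We may assume that $f\colon\N\to\N$ is itself superadditive and upper semicomputable. The group $G$ is of type $\cF_3$ by Proposition~\ref{prop:G}, and $f\preceq\dtwo_G$ by Proposition~\ref{prop:lower}. An admissible sphere of area at most $x$ defines a cycle of norm at most $x$. Since $x\log x\preceq f$, Lemma~\ref{lem:hurewicz} and Proposition~\ref{prop:upper} give $\dtwo_G\preceq f$.
\end{proof}

\begin{remark}
Proposition~\ref{prop:upper} applies to all $2$-cycles. So the homological filling function $\mathrm{FV}^3_G$ of~\cite{young} is also equivalent to $f$ when $f(x)\succeq x\log x$.
\end{remark}

\section{Proof of the inversion lemma}\label{sec:inversion}

\subsection{Strategy}
If the paths $Ju$ were edge-disjoint, we could choose an edge of each $Ju$ at random, send it to $u$, and kill the others. The paths do overlap, and correcting for the overlaps could cost a constant factor at every level. We give each level a root and use it to decide which path keeps a shared edge. The roots are chosen so that, when a path gives up an edge, its top is killed at the next level. This prevents the costs from accumulating.

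In this section, \emph{level} means a level of $\wt M$ that is a tree and has height at least $j_0$. We set $P=0$ on all apexes and on all edges of height less than $j_0$.

\subsection{Sheets}
The $2$-cells standing on a level $A$ correspond bijectively to the lifts of the bottom words to $A$. Each level $A^+$ of height greater than $j_0$ lies directly above a unique level $A$, and maps to it by a lift of $\varphi$. The \emph{$x$-edges} of $A^+$, those lying over some $x_i$, form a subtree on which this map is injective. Call the image of this subtree a \emph{sheet}, and say that it is the sheet of each $x$-edge of $A^+$. If $u\in\cE$ is not an $x$-edge, give it a sheet of its own, namely the path $Ju$.

Thus each $u\in\cE$ of height greater than $j_0$ has a sheet containing $Ju$. Distinct elements with the same sheet have edge-disjoint paths $Ju$. The endpoints of these paths are the \emph{junctions} of the sheet. Distinct junctions of a sheet are at distance at least $\lambda$, and all its other vertices have valence two in it.

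\begin{lemma}\label{lem:overlap}
The intersection of two different sheets has diameter at most $3$.
\end{lemma}

\begin{proof}
A common path of length $4$ has three interior vertices. At most one of them is a junction of the first sheet, and at most one is a junction of the second. At a remaining vertex, a path $Ju$ from the first sheet and a path $Ju'$ from the second have two consecutive edges in common. Both paths are positively oriented. By~\eqref{eq:words} they are the same lift of the same bottom word, so $u=u'$, a contradiction.
\end{proof}

\subsection{Roots and cores}
Choose a root vertex in each level of height $j_0$. In a rooted level, the \emph{gate} of a sheet is its vertex nearest to the root. Root the higher levels inductively. If $A^+$ lies directly above a rooted level, consider the sheet of its $x$-edges and take a junction nearest to the gate. The root of $A^+$ is the corresponding vertex of its subtree of $x$-edges.

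An edge of a sheet is \emph{exposed} in that sheet if it lies in the ball of radius $3$ about the gate. Let $\core(u)$ be the set of $x$-edges of $Ju$ that are not exposed in the sheet of $u$. The path $Ju$ has at least $\lambda-1$ $x$-edges and at most six exposed edges, so
\[
|\core(u)|\geq\lambda-7 .
\]
Call $u$ \emph{intact} if $\core(u)$ is all of $Ju$. In that case $u$ is an $x$-edge and $|\core(u)|=\lambda$.

\begin{lemma}\label{lem:cores}
The cores have the following properties.
\begin{enumerate}
\item If $u$ is not intact, then $u$ belongs to no core.
\item Suppose that $u\neq u'$ and that an edge $e$ of $Ju$ belongs to $\core(u')$. Then $e$ is exposed in the sheet of $u$, and the gate of the sheet of $u'$ is strictly nearer to the root than the gate of the sheet of $u$. In particular, the cores are pairwise disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Cores consist of $x$-edges, so we may assume that $u$ is an $x$-edge. Then $Ju$ contains an exposed edge. Since junctions are at least $\lambda>6$ apart, every path $Ju$ of the sheet that contains an exposed edge ends at the chosen junction nearest to the gate. So $u$ is incident to the root of its level. Any sheet containing the edge $u$ then has this root as its gate, and $u$ is exposed in it.

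(2) Let $B$ and $B'$ be the sheets of $u$ and $u'$. They are different, because $Ju$ and $Ju'$ share an edge. The geodesic from the root to $e$ passes through both gates, and whichever comes later lies in $B\cap B'$. If the gate of $B'$ lay in $B\cap B'$, then $e$ would be exposed in $B'$ by Lemma~\ref{lem:overlap}. So the gate of $B$ comes strictly later and lies in $B\cap B'$. By the same lemma, $e$ is exposed in $B$.
\end{proof}

\subsection{The random inverse}

\begin{proof}[Proof of Lemma~\ref{lem:inversion}]
For each $u\in\cE$ of height greater than $j_0$, choose a \emph{pivot} $e(u)\in\core(u)$ uniformly at random, with all choices independent. Pivots of distinct elements are distinct. Set $Pe=0$ if $e$ is not a pivot, and
\[
P\,e(u)=u-\sum_{e'}Pe' ,
\]
where, here and below, $e'$ runs over the edges of $Ju$ that are exposed in the sheet of $u$. If such an $e'$ is the pivot of $u'$, then by Lemma~\ref{lem:cores}(2) the gate for $u'$ is nearer to the root than the gate for $u$. So the formula defines $P$ by induction on the distance from the gate to the root, and property (1) holds. The same lemma shows that $e(u)$ is the only pivot among the unexposed edges of $Ju$. Hence $PJu=u$, which is property (2).

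For $e\in\core(u)$ and $k\geq1$ we have
\begin{equation}\label{eq:recursion}
P^ke=\mathbf 1_{\{e(u)=e\}}\Bigl(P^{k-1}u-\sum_{e'}P^ke'\Bigr).
\end{equation}
The expression in parentheses depends only on pivots in higher levels, and on pivots in the same level that belong to sheets with gates nearer to the root. It is therefore independent of $e(u)$.

We prove (3) and (4) together. For $u\in\cE$, let $g_k(u)$ denote either
\[
\lambda^k\,\E\|P^ku\|\qquad\text{or}\qquad\sum_{i=0}^k\lambda^i\,\E\|\Pi P^iu\| .
\]
We must show that $g_k\leq2$. In both cases $g_k(u)\leq1$ if $k=0$ or if $u$ belongs to no core. In both cases~\eqref{eq:recursion} gives
\[
g_k(e)\leq\frac{\lambda\,g_{k-1}(u)+\sum_{e'}g_k(e')}{|\core(u)|}\qquad(e\in\core(u),\ k\geq1),
\]
where in the second case we use $\Pi e=0$.

Argue by induction on $k$ and, for fixed $k$, on the distance from the root to the gate for $u$. If $u$ is intact, there are no edges $e'$, and $g_k(e)\leq g_{k-1}(u)\leq2$. If $u$ is not intact, then $g_{k-1}(u)\leq1$ by Lemma~\ref{lem:cores}(1). Each of the at most six edges $e'$ lies either in no core or in a core with a nearer gate, so $g_k(e')\leq2$. Hence
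\[
g_k(e)\leq\frac{\lambda+12}{\lambda-7}=\frac{41}{22}<2 .\qedhere
\]
\end{proof}

\section{Necessity of the conditions}\label{sec:necessity}

The following proposition completes the proof of Theorem~\ref{thm:main}. An upper semicomputable function has a recursive upper bound, so the proposition refines Papasoglu's theorem. The idea of reducing to a finite list of spheres for each area is his~\cite{papasoglu}.

\begin{prop}\label{prop:necessary}
For every group $G$ of type $\cF_3$, the function $\dtwo_G$ is equivalent to a superadditive, upper semicomputable function.
\end{prop}

\begin{proof}
Choose $W$ as in Section~\ref{sec:prelim}, with $2$-skeleton the complex of a finite presentation. If $G$ is finite, the $2$-cycles of $\wt W$ form a free abelian group of finite rank. The boundary map onto this group has a section, so $\dtwo_G(x)\simeq x$. Assume from now on that $G$ is infinite.

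By transversality, an admissible sphere of area $n$ is homotopic in the $2$-skeleton to one described by a \emph{spherical picture} with $n$ disks; see~\cite{bp} and~\cite[Section 2]{bf}. Such a picture consists of disjoint disks in $S^2$, labelled by relators or their inverses, and disjoint arcs and circles, transversely oriented and labelled by generators. The arcs end on the disks, and the labels around each disk spell its relator. Each component of the union of the disks and arcs is a spherical picture in its own right. The relative positions in $\wt W$ of its disks can be read along paths that stay close to the component. Hence the $2$-cycle of the whole picture is a sum of translates of the $2$-cycles of its components.

Let $d(n)$ be the largest value of $\Fill$ on the cycle of a connected picture with at most $n$ disks, or $0$ if there is none. Up to homeomorphism there are finitely many such pictures, and they can be listed effectively. For each of them, the statement $\Fill\leq k$ can be confirmed, when true, by searching for a $3$-chain of norm at most $k$ together with proofs of the required equalities in $G$. So $d$ is upper semicomputable, and hence so is
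\[
\bar d(n)=\max\{d(n_1)+\dots+d(n_j): n_i\geq1,\ n_1+\dots+n_j\leq n\} .
\]
By Lemma~\ref{lem:hurewicz} and the previous paragraph, $d\leq\dtwo_G\leq\bar d$. It remains to show that $\dtwo_G$ is superadditive, for then $\dtwo_G=\bar d$.

Take admissible spheres of areas $n_1,n_2$, with cycles $z_1,z_2$ and filling volumes $V_1,V_2$. Translate the second by $g\in G$, and join it to the first along a path in the $1$-skeleton. The result is an admissible sphere of area $n_1+n_2$ with cycle $z_1+gz_2$. A least filling of this cycle uses at most $V_1+V_2$ cells, and these have uniformly bounded diameter. If $g$ moves the second sphere far enough, no component of the support of the filling meets both $z_1$ and $gz_2$. The filling then contains disjoint fillings of these two cycles, so its norm is $V_1+V_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:large}]
The function $f(n)=n^2\bigl(1+\max_{i\leq n}h(i)\bigr)$ is recursive. It is superadditive because $f(n)/n$ is non-decreasing. Apply Theorem~\ref{thm:main}.
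\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spectrum}]
The exponent $1$ is realized by the trivial group, so let $\alpha>1$.

Suppose that $\alpha$ is upper semicomputable. The function $\lfloor n^\alpha\rfloor$ is superadditive. For $n\geq2$, we have $\lfloor n^\alpha\rfloor\leq k$ if and only if $n^r<k+1$ for some rational $r>\alpha$. So this function is upper semicomputable, and Theorem~\ref{thm:main} applies.

Conversely, suppose that $x^\alpha\simeq\dtwo_G$. By Proposition~\ref{prop:necessary}, $x^\alpha\simeq g$ for an upper semicomputable function $g$. Since $\alpha>1$, there are integers $C$ and $n_0\geq2$ with
\begin{equation}\label{eq:power}
n^\alpha/C\leq g(n)\leq Cn^\alpha\qquad(n\geq n_0).
\end{equation}
A rational number $r$ exceeds $\alpha$ if and only if $Cg(n)<n^r$ for some $n\geq n_0$. This condition is recursively enumerable.

Finally, if $x^\alpha$ is equivalent to a recursive function $g$, then~\eqref{eq:power} shows that $\log g(n)/\log n$ approximates $\alpha$ to within $\log C/\log n$, so $\alpha$ is computable. Let $I$ be a recursively enumerable, non-recursive set of positive integers. Then $\alpha=2-\sum_{i\in I}4^{-i}$ lies in $(1,2)$ and is upper semicomputable but not computable. This proves the last assertion.
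\end{proof}

\end{document}
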